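\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\h}{\mathfrak h}
\newcommand{\Uo}{\mathrm U(1)}
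\newcommand{\PDz}{\mathcal{PD}_0(G)}
\newcommand{\PSL}{\mathcal P_{SL\beta}}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\title{The classification of $2$-d Fermionic SPT\\ without CRT symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Ogata's invariant of two-dimensional Fermionic SPT phases with on-site finite group symmetry $G$ has a doubled structure, which is known to disappear under CRT symmetry. We remove the CRT assumption and lift the invariant to $\Hom(\Omega_3^{spin}(BG),\R/\Z)$. The lifted index is additive, takes every value, and is a complete invariant once on-site ancillas are allowed. The same proof shows that $H^3(G,\Uo)$ completely classifies the stable SPT phases of two-dimensional quantum spin systems.
\end{abstract}

\section{Introduction}

Symmetry protected topological (SPT) phases go back to Gu and Wen \cite{GW}. A symmetric Hamiltonian with a unique gapped ground state may be connected to an on-site Hamiltonian by a gapped path, and yet by no symmetric gapped path. The problem is to list such Hamiltonians up to symmetric gapped paths. For two-dimensional Fermions with a finite on-site unitary symmetry $G$, the conjectured answer \cite{KTTW,WG} is
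\[
\cG(G):=\Hom(\Omega_3^{spin}(BG),\R/\Z).
\]
In this paper we prove this conjecture in the setting of \cite{2df}, with on-site ancillas allowed.

We first recall the description of $\cG(G)$ by Brumfiel and Morgan \cite[Theorems 1.1, 1.2]{BM}. Its elements are the classes of triples
\[
(c,\kappa,a)\in C^3(G,\Uo)\times Z^2(G,\Z_2)\times H^1(G,\Z_2),\qquad
\delta c=(-1)^{\kappa\cup\kappa},
\]
where $\delta$ is the group coboundary, under the relation
\begin{equation}\label{rel}
(c,\kappa,a)\sim\big((-1)^{\kappa\cup m+m\cup(\kappa+\delta m)}\,\delta\sigma\cdot c,\ \kappa+\delta m,\ a\big)
\end{equation}
with $m\in C^1(G,\Z_2)$ and $\sigma\in C^2(G,\Uo)$. The component $a$ is additive. On its kernel $\cG_0(G)$ the group law is
\begin{equation}\label{law}
[c_1,\kappa_1,0]+[c_2,\kappa_2,0]=[(-1)^{\kappa_1\cup_1\kappa_2}c_1c_2,\ \kappa_1+\kappa_2,\ 0],
\end{equation}
and $0\to H^3(G,\Uo)\to\cG_0(G)\to H^2(G,\Z_2)$ is exact. For example, $\cG(\Z_2)\cong\Z_8$.

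The systems of \cite{2df} have an even number $d$ of Majorana operators at each site of $\Z^2$, on which $G$ acts by a real orthogonal representation $U$. The set $\PSL$ consists of the invariant, even, uniformly bounded finite range interactions which have a unique gapped ground state and are connected to a reference on-site interaction $\Phi_p$ by a smooth gapped path of finite range interactions. Two of them satisfy $\Phi_0\sim_\beta\Phi_1$ if they are connected by such a path of invariant interactions; see Definitions 1.3 and 1.4 of \cite{2df}. We write $\Phi\oplus\Phi'$ for the decoupled sum on the system $(d+d',U\oplus U')$.

Ogata \cite{2df} constructed an invariant $\cT_\Phi\in\PDz$ of $\sim_\beta$. The set $\PDz$ is defined like $\cG(G)$, except that $c,\sigma$ take values in $\Uo\oplus\Uo$ and $\kappa,m$ in $\Z_2\oplus\Z_2$, with $g$ exchanging the two summands when $a(g)=1$. There is a diagonal map
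\[
\Delta:\cG(G)\to\PDz,\qquad [c,\kappa,a]\mapsto[(c,c),(\kappa,\kappa),a].
\]
The main theorem of \cite{CRT} says that $\cT_\Phi$ lies in the image of $\Delta$ if $\Phi$ also has a CRT symmetry.

\begin{rem}
The image of $\Delta$ is identified with $\cG(G)$ in \cite{CRT}, but $\Delta$ need not be injective. By Lemma \ref{shapiro} below, it sends the four odd elements of $\cG(\Z_2)\cong\Z_8$ to one point. An index with values in $\cG(G)$ therefore needs information which $\cT_\Phi$ does not contain.
\end{rem}

Completeness of SPT indices is known for spin chains; see \cite{KSY}. For two-dimensional spin systems, the $H^3(G,\Uo)$-valued index predicted in \cite{CGLW} was constructed in \cite{2dSPT,So}. Bols, De Roeck, De Wilde and Carvalho \cite{BDDC} proved that it is complete among states prepared by a finite depth circuit which commutes with the symmetry, and they record the general case as open. Homotopy theoretic approaches are developed in \cite{Ku,CGT}; the latter concerns finite depth circuits and blend equivalence. We assume neither strict locality of the state nor a symmetric entangler.

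We can now state our theorem.

\begin{thm}\label{main}
There is an index $\Ind(\Phi)\in\Hom(\Omega_3^{spin}(BG),\R/\Z)$, defined for all $(d,U)$ and all $\Phi\in\PSL$, with the following properties.
\begin{description}
\item[(i)] $\cT_\Phi=\Delta(\Ind(\Phi))$. In particular $\cT_\Phi$ is diagonal, with or without CRT symmetry.
\item[(ii)] $\Ind(\Phi\oplus\Phi')=\Ind(\Phi)+\Ind(\Phi')$.
\item[(iii)] Every value is attained, for suitable $(d,U)$.
\item[(iv)] $\Phi_0,\Phi_1\in\PSL$ have the same index if and only if $\Phi_0\oplus\Phi_0'\sim_\beta\Phi_1\oplus\Phi_1'$ for some invariant on-site interactions $\Phi_0',\Phi_1'$ with unique gapped ground states on a system $(d',U')$.
\end{description}
\end{thm}

Theorem \ref{states} below is the corresponding statement for states, and it includes spin systems. We make no claim about completeness without ancillas, and, as in \cite{2df}, translation invariance is not imposed.

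\section{Proof}

The main task is to trivialize a state whose index vanishes. We move the symmetry onto a sparse lattice of $G$-valued spins. This turns the state into a superposition of decorated domain walls, as in the picture of \cite{CLV,WG}; ancillas of this kind are used for spin chains in \cite{SS}. Cutting the walls leaves only parities and phases, which are governed by group cohomology. The cuts produce small errors everywhere in the plane, and we remove these by a symmetric Newton iteration (Lemma \ref{newton}).

\subsection{Stable equivalence of states}

A \emph{system} assigns to each $x\in\Z^2$ a graded Hilbert space $\h_x$, of uniformly bounded dimension, with a representation of $G$ by even unitaries. It is \emph{neutral} if these representations are trivial. All tensor products are graded. We write $\A_X=\bigotimes_{x\in X}B(\h_x)$, $\A=\A_{\Z^2}$, and $\beta_g^X$ for the action of $g$ on the sites in $X$. States are even, automorphisms are graded, and automorphisms of $\A_X$ are extended by the identity. A \emph{product state} is given by a homogeneous unit vector, the vacuum, at each site. We denote by $n_x$ the projection onto the orthogonal complement of the vacuum at $x$. The letter $f$ denotes decreasing functions with $f(r)=O(r^{-\infty})$.

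An \emph{interaction} $V$ assigns an even self-adjoint $V(Z)\in\A_Z$ to each rectangle $Z$, with $\|V\|_p:=\sup_Z(1+\diam Z)^p\|V(Z)\|<\infty$ for all $p$. An automorphism $\alpha$ is \emph{quasi-local} if it is generated in unit time by a termwise piecewise continuous family of interactions which is bounded in each norm. It is \emph{symmetric} if all terms can be chosen invariant. Both classes are groups, and finite depth circuits of even gates are quasi-local. Keeping only the terms inside $X$ defines $\alpha_X$.

We use two standard consequences of Lieb--Robinson bounds \cite{NSY,2dSPT,2df}. Suppose that the generators of $\alpha$ and $\alpha'$ differ only in terms which meet $W$.
\begin{description}
\item[(L1)] $\|(\alpha-\alpha')|_{\A_X}\|\le\sum_{x\in X}f(\dist(x,W))$, where $f$ depends only on the bounds on the generators.
\item[(L2)] If $\dist(x,Y^c)\ge c|x|-c'$ on $W$ for some $c>0$, then $\alpha=\Ad v\circ\alpha'\circ\zeta$ with $\zeta\in\Aut(\A_Y)$ and an even unitary $v\in\A$.
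\end{description}
Let $X^r$ be the $r$-neighborhood of $X$. We call an automorphism $\gamma$ \emph{$f$-local} if
\begin{equation}\label{floc}
\dist(\gamma^{\pm1}(A),\A_{X^r})\le f(r)|X|\,\|A\|,\qquad A\in\A_X,\quad X\text{ finite},\quad r\ge0 .
\end{equation}
By (L1), every quasi-local automorphism is $f$-local for some $f$.

An \emph{SPT state} is an invariant state $\omega=\omega_0\alpha$, with $\omega_0$ a product state and $\alpha$ quasi-local. Neither $\omega_0$ nor $\alpha$ is required to respect the symmetry. Invariant product states are called \emph{trivial}. We write $\omega\sim\omega'$ if
\begin{equation}\label{stable}
\omega\otimes\tau=(\omega'\otimes\tau')\circ\alpha
\end{equation}
for trivial $\tau,\tau'$ and a symmetric $\alpha$, after an identification of the two systems by even on-site intertwiners. The classes form a commutative monoid $\cS(G)$ under $\otimes$, and they can be pulled back along group homomorphisms. Neutral SPT states represent $0$.

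\begin{thm}\label{states}
There is an isomorphism $\Ind:\cS(G)\to\cG(G)$, natural in $G$. The analogous monoid for spin systems, where all spaces including the ancillas are purely even, is isomorphic to $H^3(G,\Uo)$.
\end{thm}

Up to isomorphism, the graded representation $\h_x\otimes\ell^2(G)\otimes\C^{1|1}$ depends only on $\dim\h_x$. This has three consequences. First, we may and do assume that every site has vectors of both parities. Second, suppose that two systems with the same on-site dimensions are identified by even intertwiners on disjoint blocks of bounded diameter. This identification preserves the classes, because after stacking it is an on-site isomorphism followed by a symmetric circuit. Third, if $\omega$ and $\omega'$ in \eqref{stable} live on the same system, then $\tau,\tau'$ can be taken on a common system, and no identification is needed.

\subsection{The index}

For a pure state $\varphi$ with GNS representation $\pi_\varphi$, set $M_\varphi(X)=\pi_\varphi(\A_X)''$. An element of $M_\varphi(X)$ which graded-commutes with $M_\varphi(X)$ graded-commutes with $\pi_\varphi(\A)$, so it is a scalar. In particular the even part of the center is trivial. Hence the restrictions of two pure states to $\A_X$ are either disjoint or quasi-equivalent. We write $\varphi\simeq_X\psi$ in the second case, which occurs whenever $\|(\varphi-\psi)|_{\A_X}\|<2$.

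The next two lemmas are versions of Powers' theorem \cite{Po} and of the split property analysis of \cite{BO,2df}.

\begin{lem}\label{powers}
For infinite $X$, any two pure states $\varphi,\psi$ of $\A_X$ are related by an automorphism of $\A_X$.
\end{lem}
\begin{proof}
Suppose that the states agree on a finite set $F$, and let $F'\supset F$ be finite. The GNS space of $\varphi$ is $\h_F\otimes\h_{F'\setminus F}\otimes\cH'$, and $\cH'$ has infinite dimension in both parities. It therefore contains a purification of $\psi|_{F'}$ with the parity of the GNS vector. Both vectors purify $\varphi|_F$, so they are related by an even unitary on the last two factors. By Kadison transitivity there is an even unitary $u\in\A_{X\setminus F}$ with $\varphi\Ad u=\psi$ on $\A_{F'}$.

Apply this alternately to the two states, along finite sets $\emptyset=F_0\subset F_1\subset\cdots$ exhausting $X$. We get $u_j\in\A_{X\setminus F_{2j-2}}$ and $v_j\in\A_{X\setminus F_{2j-1}}$. Choose $F_{2j}$ so large that $\Ad(u_1\cdots u_j)^*$ maps the first $j$ elements of a dense sequence to within $2^{-j}$ of $\A_{F_{2j}}$, and choose $F_{2j+1}$ likewise for $v_1\cdots v_j$. Then $\Ad(u_1\cdots u_j)$, $\Ad(v_1\cdots v_j)$ and their inverses converge pointwise. The limits $\eta,\eta'$ satisfy $\varphi\eta=\psi\eta'$.
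\end{proof}

Let $\rho_\pm$ be two rays from a point $o$ in different directions. A \emph{wall state} is a state $\varphi=\omega_0\gamma$, with $\gamma$ quasi-local, such that $\varphi(n_x)\le f(\dist(x,\rho_+\cup\rho_-))$. Let $D$ be the disc of radius $\ell$ about $o$. Let $Z_\pm$ consist of the sites outside $D$ within a small fixed angle of $\rho_\pm$, and put $Z=Z_+\cup Z_-$.

\begin{lem}\label{wall}
For a wall state we have
\begin{equation}\label{walleq}
\sum_{x\notin Z\cup D}\varphi(n_x)=O(\ell^{-\infty}),\qquad
\big\|\varphi|_Z-\varphi|_{Z_+}\otimes\varphi|_{Z_-}\big\|=O(\ell^{-\infty}).
\end{equation}
The constants depend only on $f$, the angles and the bounds on the generator of $\gamma$. There is $b\in\{0,1\}$, the \emph{type} of $\varphi$, such that $M_\varphi(Z_\pm)\cong B(\cH_\pm)\otimes\mathrm{Cl}_b$, where $\mathrm{Cl}_b$ is the complex Clifford algebra with $b$ generators. If $b=0$, then $\varphi$ is unitarily equivalent to $\varphi_+\otimes\varphi_-\otimes\omega_0|_{Z^c}$ with pure states $\varphi_\pm$ of $\A_{Z_\pm}$.
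\end{lem}
\begin{proof}
The first estimate is immediate. For the second, take a half plane $Y$ whose boundary bisects the angle between the rays, and compare $\gamma$ with $\gamma_Y\otimes\gamma_{Y^c}$ by (L1).

The other statements are insensitive to finitely many sites, so let $\ell$ be large. By the first estimate, the strong limit $\prod_{x\notin Z\cup D}(1-n_x)$ is nonzero. The GNS space is therefore the tensor product of an irreducible representation of $\A_Z$ and the vacuum representation of $\A_{Z^c}$. The state $\varphi|_{Z_+}\otimes\varphi|_{Z_-}$ is a restriction of the pure state $\varphi\otimes\varphi$. By the second estimate it is quasi-equivalent to $\varphi|_Z$. Hence $M_\varphi(Z_+)\otimes M_\varphi(Z_-)$ is a type I factor. Each $M_\varphi(Z_\pm)$ is the range of a normal conditional expectation on it, and so is atomic \cite{To}. As its even center is trivial, it has the form $B(\cH_\pm)\otimes\mathrm{Cl}_{b_\pm}$. The product is a factor only if $b_+=b_-$. The last assertion follows.
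\end{proof}

Thus the type is $0$ exactly when $M_\varphi(X)$ is a factor, where $X$ is any set which, up to finitely many sites, contains a cone about one ray and avoids a cone about the other. The type is additive modulo $2$ under stacking.

Let $\omega=\omega_0\alpha$ be an SPT state, and let $X$ be a sector bounded by two rays. Then $\omega\beta_g^X\alpha^{-1}$ is a wall state. Indeed, $\alpha^{-1}(n_x)$ is almost supported in a disc on which $\beta_g^X$ acts as $\beta_g$ or as the identity, and $\omega$ is invariant. Write $\beta^U_g$ for the action on $H_U=\{y\ge1\}$, and let $a_\omega(g)$ be the type of $\omega\beta_g^U\alpha^{-1}$. This is the $H^1$ index of \cite{2df}.

Put $C_t=\{(x,y):x>0,\ |y|\le tx\}$. For $0<t<T$, a \emph{$(t,T)$-lift} of $g$ is an automorphism
\[
\theta=\beta_g^U\eta,\qquad \eta\in\Aut(\A_{C_t}),\qquad\text{with}\quad\omega\theta\simeq_{C_T}\omega .
\]
It extends to an automorphism of $M:=M_\omega(C_T)$. Products and inverses of lifts are lifts of the corresponding group elements. We say that a homogeneous unitary $u$, of parity $|u|$, \emph{implements} $\eta$ if $uAu^*=(-1)^{|u||A|}\eta(A)$ for all homogeneous $A\in\pi_\omega(\A)$.

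\begin{lem}\label{lift}
An element $g$ has a $(t,T)$-lift if and only if $a_\omega(g)=0$. A lift of $1$ is implemented by a homogeneous unitary of $M$, which is determined up to a phase by its action on $M$.
\end{lem}
\begin{proof}
Let $r<r'$. By (L2), on $\A_{C_r}$ each of $\alpha^{\pm1}$ agrees with an automorphism of $\A_{C_{r'}}$ followed by an inner automorphism. Thus composition with $\alpha^{\pm1}$ turns $\simeq_{C_{r'}}$ into $\simeq_{C_r}$, and conjugation by $\alpha^{\pm1}$ maps $\Aut(\A_{C_r})$ into $\Aut(\A_{C_{r'}})$ modulo inner automorphisms.

Put $\varphi=\omega\beta_g^U\alpha^{-1}$. If $a_\omega(g)=0$, Lemmas \ref{powers} and \ref{wall} give $\eta\in\Aut(\A_{C_{t/2}})$ with $\varphi\eta\simeq_{C_{2T}}\omega_0$. Then $\omega\beta_g^U\alpha^{-1}\eta\alpha\simeq_{C_T}\omega$, which gives a lift. Conversely, a lift gives $\eta'\in\Aut(\A_{C_r})$ with $\varphi\eta'\simeq_{C_r}\omega_0$, for $t<r<T$. Then $M_\varphi(C_r)$ is a factor.

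Let $\eta$ be a lift of $1$, and let $t<r<T$. By (L2), $\pi_\omega\cong(\pi_1\otimes\pi_2)\zeta$ with irreducible representations $\pi_1,\pi_2$ of $\A_{C_r},\A_{C_r^c}$ and $\zeta\in\Aut(\A_{C_T\setminus C_t})$. Since $\eta$ commutes with $\zeta$, we get $\pi_1\eta\cong\pi_1$. The intertwiner is homogeneous. If it is odd, we multiply it by the grading operator of $\pi_1$. The result is an element of $\pi_\omega(\zeta^{-1}\A_{C_r})''\subset M$ which implements $\eta$. Uniqueness holds because only scalars in $M$ graded-commute with $M$.
\end{proof}

Suppose that $a_\omega=0$. Choose lifts $\theta_g$, and unitaries $u(g,h)\in M$ implementing $\theta_g\theta_h\theta_{gh}^{-1}$. Put $\kappa(g,h)=|u(g,h)|$. By uniqueness,
\begin{equation}\label{cdef}
\theta_g(u(h,k))\,u(g,hk)=c(g,h,k)\,u(g,h)\,u(gh,k)
\end{equation}
for a phase $c(g,h,k)$, and $\delta\kappa=0$. Reduce $\theta_g\theta_h(u(k,l))\,\theta_g(u(h,kl))\,u(g,hkl)$ by \eqref{cdef} in the two possible ways, using
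\begin{equation}\label{pass}
\theta_g\theta_h(A)\,u(g,h)=(-1)^{\kappa(g,h)|A|}\,u(g,h)\,\theta_{gh}(A).
\end{equation}
This gives $\delta c=(-1)^{\kappa\cup\kappa}$. We set
\[
I(\omega)=[c,\kappa,0]\in\cG_0(G),\qquad \kappa(\omega)=[\kappa]\in H^2(G,\Z_2).
\]
This is the construction of \cite{EN,2dSPT,2df}, written as a graded form of Connes' obstruction \cite{Co}.

\begin{prop}\label{index}
The map $a:\cS(G)\to H^1(G,\Z_2)$, and the map $I:\cS_0(G)\to\cG_0(G)$ on its kernel $\cS_0(G)$, are well defined natural homomorphisms.
\end{prop}
\begin{proof}
By Lemma \ref{lift}, $a_\omega$ does not depend on $\alpha$, and its zero set is a subgroup. Applied to $\omega\otimes\omega$ with symmetry $G\times G$, this shows that $\{(g,h):a_\omega(g)=a_\omega(h)\}$ is a subgroup. Hence $a_\omega(g)=a_\omega(h)$ implies $a_\omega(gh^{-1})=0$, and $a_\omega$ is a homomorphism.

Let $\theta_g'$ be other lifts, let $v_g$ implement $\theta'_g\theta_g^{-1}$, and put $m(g)=|v_g|$. We may take $u'(g,h)=v_g\theta_g(v_h)u(g,h)v_{gh}^*$. Then $\kappa'=\kappa+\delta m$, and
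\begin{align*}
&\theta'_g(u'(h,k))\,u'(g,hk)\\
&\quad=(-1)^{m(g)\kappa'(h,k)}\,v_g\theta_g(v_h)\,\theta_g\theta_h(v_k)\,\theta_g(u(h,k))\,u(g,hk)\,v_{ghk}^*\\
&\quad=(-1)^{m(g)\kappa'(h,k)+\kappa(g,h)m(k)}\,c(g,h,k)\,u'(g,h)\,u'(gh,k)
\end{align*}
by \eqref{cdef} and \eqref{pass}. A change of the phases of $u$ multiplies $c$ by a coboundary. This is exactly \eqref{rel}. The class is also independent of $(t,T)$, since a $(t,T)$-lift is a $(t',T')$-lift for $t\le t'<T'\le T$.

For a stack of two states we take $u=u_1u_2$. Reordering in \eqref{cdef} produces the sign with exponent $\kappa_1(g,hk)\kappa_2(h,k)+\kappa_1(gh,k)\kappa_2(g,h)$, which gives \eqref{law}. Trivial states have the lifts $\beta^U_g$, so their invariants vanish. Naturality is clear.

Finally let $\alpha$ be any symmetric automorphism. By (L2), $\alpha_{C_4}=\Ad v\circ\alpha_{C_4\setminus C_1}\zeta$ with $\zeta\in\Aut(\A_{C_2})$. A rectangle in $C_4\setminus C_1$ lies in $H_U$ or in its complement, so $\alpha_{C_4\setminus C_1}$ commutes with every $(1,5)$-lift $\theta$ for $\omega$. Hence $\zeta^{-1}\theta\zeta$ is a $(2,5)$-lift for $\omega\alpha_{C_4}$. In the representation $\pi_\omega\alpha_{C_4\setminus C_1}\zeta$ it induces the same automorphism of $M_\omega(C_5)$ as $\theta$. Again by (L2), the GNS representations of $\omega\alpha_{C_4}$ and $\omega\alpha$ are equivalent on $\A_{C_3}$, so these two states have the same $(2,3)$-lifts. The same applies to $\alpha^{-1}$. Thus $a$ and $I$ are unchanged by $\alpha$.
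\end{proof}

\subsection{A free Fermion example}

We need one computation, for the usual generator of $\Z_8$ \cite{GL}.

\begin{lem}\label{free}
For $G=\Z_2$ there is an SPT state $\omega_*$ with $\kappa(\omega_*\otimes\omega_*)\ne0$. In particular $a_{\omega_*}\neq0$.
\end{lem}
\begin{proof}
Let $J$ be the complex structure of a gapped $p+ip$ superconductor on $\cK=\ell^2(\Z^2;\R^2)$. It is translation invariant with exponentially decaying kernel, and $P=(1+iJ)/2$ has Chern number $\pm1$. Let $\omega_*$ be the pure quasi-free state over $\cK\oplus\cK$ given by $J_1=J\oplus(-J)$. The generator $g$ of $\Z_2$ acts by $-1$ on the first summand. The on-site complex structure $J_0=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ anticommutes with $J_1$, so $\exp(\frac\pi4J_0J_1)$ conjugates $J_0$ to $J_1$. Hence $\omega_*$ is an SPT state.

Up to a neutral SPT-independent tensor factor on which the automorphisms below act trivially, $\omega_*\otimes\omega_*$ is the gauge invariant quasi-free state of $P$ over $\ell^2(\Z^2;\C^2)$, and $g$ acts by $e^{i\pi}$. Let $\chi,\chi_R,\chi_\pm$ be the indicator functions of $H_U$, of $\{x>0\}$ and of $\pm C_1$. Put
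\[
\bar\chi=P\chi P+P^\perp\chi P^\perp,\qquad k_\pm=\chi_\pm(\bar\chi-\chi)\chi_\pm .
\]
The kernel of $\bar\chi-\chi$ decays exponentially away from the diagonal and from the $x$-axis. So $\chi+k_++k_-\equiv\bar\chi$, where $\equiv$ is equality modulo trace class operators. Since $\bar\chi$ commutes with $P$, the Bogoliubov automorphism of $e^{i\pi(\chi+k_++k_-)}$ is unitarily implementable. Therefore that of $e^{i\pi(\chi+k_+)}$ is a lift $\theta_g$.

Take $\theta_1=\mathrm{id}$, and put $v_\pm=e^{2\pi i(\chi+k_\pm)}$. Then $\theta_g^2$ is given by $v_+$. The parity $\kappa(g,g)$ of its implementer is the Fredholm index of $Pv_+P+P^\perp$ modulo $2$ \cite{CHO}. Let $w=e^{2\pi iP\chi P}$. We have $v_\pm-1=\chi_\pm(v_\pm-1)\chi_\pm$ and
\[
w-1\equiv P(v_+-1)P+P(v_--1)P .
\]
Since $\chi_+P(1-\chi_R)\equiv0\equiv\chi_-P\chi_R$, we get $[w,\chi_R]\equiv0$ and $\chi_R(w-1)\chi_R\equiv P(v_+-1)P$. Up to signs, the index is therefore
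\[
\Tr(w^*\chi_Rw-\chi_R)=\Tr(w^*P\chi_RPw-P\chi_RP)=2\pi i\Tr[P\chi_RP,P\chi P].
\]
The first equality uses $wP^\perp=P^\perp$, and the second is Duhamel's formula. The last expression is the Kubo formula for the Chern number \cite{ASS}. Hence $\kappa(g,g)=1$. If $a_{\omega_*}$ were $0$, we would have $\kappa(\omega_*\otimes\omega_*)=2\kappa(\omega_*)=0$.
\end{proof}

\subsection{States close to a trivial state}

It is essential that the threshold in the next lemma does not depend on the on-site dimensions.

\begin{lem}\label{newton}
For every $f$ there is $\delta_0>0$ with the following property. Let $\psi=\omega_0\gamma$ be an invariant state, with $\omega_0$ a product state and $\gamma$ an $f$-local automorphism. Let $n_x$ refer to a trivial state $\tau$. If $\psi(n_x)\le\delta_0^2$ for all $x$, then $\psi\alpha=\tau$ for a symmetric quasi-local $\alpha$.
\end{lem}
\begin{proof}
We use the maximum norm on $\Z^2$, with balls $B(x,r)$. Let $r(\delta)\ge10$ be the least integer such that $r^2f(r/10)\le\delta^4$ for all $r\ge r(\delta)$. For $\delta_0\le1/2$ put
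\[
\delta_j=\delta_0^{(3/2)^j},\qquad R_j=1000^j\,r(\delta_j).
\]
For every $\varepsilon>0$ we have $R_j\le C_{f,\varepsilon}\delta_j^{-\varepsilon}$. We construct circuits $\alpha_j$ with invariant gates, enlarging supports by at most $52R_j$, such that $\psi_j=\psi\alpha_0\cdots\alpha_{j-1}$ satisfies $\psi_j(n_x)\le\delta_j^2$.

Assume this up to step $j$. Write $\delta=\delta_j$ and $R=R_j$, and let $\Psi$ be the GNS vector of $\psi_j$. The earlier circuits together enlarge supports by at most $R/10$. Hence, for operators of norm one in a ball of radius $2R$, the automorphism $\gamma_j=\gamma\alpha_0\cdots\alpha_{j-1}$ and its inverse enlarge supports by $R/5$ up to an error $O(\delta^4)$. All implied constants are absolute. In particular
\begin{equation}\label{cluster}
\psi_j(n_yn_z)=O(\delta^4)\qquad\text{for }|y-z|>R/2 .
\end{equation}

Order the sites lexicographically, and define the invariant projections
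\[
q_x=n_x\prod_{y<x,\ |y-x|\le R}(1-n_y).
\]
Let $Q_x$ be the vacuum projection of $\omega_0$ on $B(x,2R)$. Let $P_x\in\A_{B(x,3R)}$ be even, self-adjoint and within $O(\delta^4)$ of $\gamma_j^{-1}(Q_x)$. Then
\[
P_x\Psi=\Psi+O(\delta^4),\qquad P_xq_xP_x=\psi_j(q_x)P_x+O(\delta^4).
\]
It follows that $\|q_xP_x\|=O(\delta)$ and $\|P_xq_x\Psi\|=O(\delta^2)$. Let $k_x$ be the average of $q_xP_x-P_xq_x$ over $G$. It is even, invariant, skew-adjoint and supported in $B(x,3R)$. Since $q_x$ and $\Psi$ are invariant,
\begin{equation}\label{kx}
\|k_x\|=O(\delta),\qquad k_x\Psi=q_x\Psi+O(\delta^2).
\end{equation}

Tile the lattice by squares $S$ of side $7R$, colored periodically with four colors. The gates $\exp(\sum_{x\in S}k_x)$ of one color have disjoint supports of diameter at most $13R$. Let $\alpha_j$ be the conjugation by these four layers. Only boundedly many gates act on $n_y$. Expanding them and using \eqref{kx} and $\|n_y\Psi\|\le\delta$, we obtain
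\begin{align*}
\alpha_j(n_y)\Psi&=n_y\Psi+\sum_{|x-y|\le3R}[k_x,n_y]\Psi+O(R^4\delta^2)\\
&=n_y\Big(1-\sum_{|x-y|\le3R}q_x\Big)\Psi+O(R^4\delta^2).
\end{align*}
The operator in the last line is a function of the commuting projections $n_z$, bounded by $O(R^2)$. Suppose that $n_y=1$ and that all occupied sites of $B(y,4R)$ lie in $B(y,R/2)$. Then exactly one $q_x$ in the sum equals $1$, namely that of the first of these sites, and the function vanishes. Its square is therefore at most $O(R^4)\sum_{R/2<|z-y|\le4R}n_yn_z$. By \eqref{cluster},
\[
\psi_{j+1}(n_y)^{1/2}=\|\alpha_j(n_y)\Psi\|=O(R^4\delta^2)\le\delta^{3/2}
\]
if $\delta_0$ is small in terms of $f$. This completes the induction.

Run $\alpha_j$ during the time interval $[1-2^{-j},1-2^{-j-1}]$, with continuous time profiles. Its generating terms have norm $O(2^jR_j^2\delta_j)$ and diameter at most $13R_j$. The resulting family is bounded in every $\|\cdot\|_p$. It generates a symmetric $\alpha$ with $\psi\alpha(n_y)=\lim_j\psi_j(n_y)=0$ for all $y$. Hence $\psi\alpha=\tau$.
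\end{proof}

\subsection{Local cochains}

Triangulate the plane by equilateral triangles of side $L$, with one horizontal edge direction and in generic position with respect to $\Z^2$. Let $\Sigma$ be a finite free $G$-set. To each vertex $v$ attach an even \emph{spin} $\ell^2(\Sigma)$, placed at a nearest site. Let $\omega_+$ be the product of the uniform superpositions $|+\rangle$. Spin configurations are denoted by $s=(s_v)$.

Let $A$ be an abelian group. Let $\cC^p(A)$ be the group of $p$-cochains of the triangulation whose value on each cell is an $A$-valued function of the spins within a bounded distance, the \emph{range}, of that cell. We write $d$ for the spatial coboundary. A \emph{variation} is an $A$-valued function $z(s,s')$ of pairs of configurations which differ at no more than one vertex. It is required to depend only on the spins within a bounded distance of that vertex, and to sum to zero along every closed loop of configurations. The variations form a group $\cL(A)$. The variation of $F\in\cC^2(A)$ is $\sum_t(F_t(s')-F_t(s))$, summed over the positively oriented triangles. The group $G$ acts by $(gF)(s)=F(g^{-1}s)$.

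\begin{lem}\label{descent}
The sequence
\[
0\to A\to\cC^0(A)\xrightarrow{d}\cC^1(A)\xrightarrow{d}\cC^2(A)\to\cL(A)\to0
\]
is exact, and $H^n(G,\cC^p(A))=0$ for $n\ge1$. In both statements the range of a primitive, in units of $L$, can be bounded in terms of the given range.
\end{lem}
\begin{proof}
Fix a base point in $\Sigma$. By inclusion--exclusion, a function of finitely many spins is uniquely a sum $\sum_SF_S$, where $F_S$ depends on the spins in $S$ and vanishes if one of them is at the base point. A variation integrates to a function of the configurations which equal the base point almost everywhere. Decomposing this function identifies $\cL(A)$ with the families $(F_S)_{S\ne\emptyset}$ with $\diam S$ bounded.

The sequence now splits according to $S$. For $S=\emptyset$ it is the augmented cochain complex of the plane, which is exact. For $S\neq\emptyset$ the cochains are supported near $S$, and the last map is summation over triangles. Exactness holds, with primitives supported near $S$, because the compactly supported cohomology of a disc is concentrated in degree two, where it is given by summation.

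For the second statement choose an equivariant map $r:\Sigma\to G$ and a vertex $v$ of each cell. Inserting $r(s_v)$ as the first argument of a homogeneous group cochain is a contracting homotopy.
\end{proof}

The connecting maps give two consequences.
\begin{description}
\item[(D1)] Let $k\in\cC^2(\Z_2)$ be invariant with zero variation. Solve $k=d\lambda$, $\delta\lambda=d\mu$, $\delta\mu=\xi$. The class $[\xi]\in H^2(G,\Z_2)$ is well defined. If it vanishes, then $k=dj$ for an invariant $j$ whose range is bounded in terms of that of $k$.
\item[(D2)] Let $z\in\cL(\Uo)$ be invariant. Write it as the variation of $F$, and solve $\delta F=dJ$, $\delta J=dK$, $\delta K=\nu$. The map $z\mapsto[\nu]$ is onto $H^3(G,\Uo)$. If $[\nu]=0$, then $F$ can be chosen invariant.
\end{description}
In the situation of (D2), let $D_z=\Ad\prod_tF_t$. This diagonal circuit depends only on $z$, so it commutes with $G$. Thus $\omega_z:=\omega_+D_z^{-1}$ is an SPT state, of the kind introduced in \cite{CGLW}.

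\begin{lem}\label{diag}
We have $a_{\omega_z}=0$ and $I(\omega_z)=[\nu,0,0]$. If $I(\omega_z)=0$, then $\omega_z$ represents $0$ in $\cS(G)$.
\end{lem}
\begin{proof}
Choose a horizontal line of the triangulation so high that $F,J,K$ on and above it involve only spins in $H_U$. Orient it to the right. Let $\zeta$ be the conjugation by those $F_t$ below the line which involve a spin in $H_U$. These triangles lie in a strip. By Stokes' formula, $\beta_g^U$ multiplies the product of the $F_t$ above the line by $\prod_eJ_g(e)$, where $e$ runs over the line. Hence
\[
\zeta\circ\Ad\Big(\prod_eJ_g(e)^{-1}\Big)\circ\beta_g^U\circ\zeta^{-1}
\]
preserves $\omega_z$. In $\zeta$ and in the product over $e$, keep only the cells to the right of a vertex $v_0$ of the line. Choose $v_0$ so far right that the remaining gates lie in $C_1$. Only finitely many discarded gates meet $C_2$, so we obtain a $(1,2)$-lift $\theta_g$. By $\delta J=dK$, the product $\theta_g\theta_h\theta_{gh}^{-1}$ telescopes to $\Ad K_{g,h}(v_0)$. Then \eqref{cdef} gives $c=\delta K=\nu$. If $[\nu]=0$, then $D_z$ has invariant gates by (D2).
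\end{proof}

\subsection{Reduction to frozen states}

We now consider systems which consist of the spins and of further neutral degrees of freedom, called \emph{matter}. Grouping each spin with the matter of two adjacent triangles gives a \emph{coarse lattice} $\Z^2$. For a configuration $s$ of finitely many spins, let $E_s$ be the corresponding projection.

\begin{defn}
A \emph{frozen sequence} is a sequence of SPT states $\psi_L=(\omega_+\otimes\omega_0)\gamma_L$ on such systems, with $L\to\infty$ through integers and $\Sigma$ fixed, satisfying the following.
\begin{description}
\item[(F1)] $\gamma_L$ is quasi-local and fixes all functions of the spins.
\item[(F2)] On the coarse lattice, $\gamma_L$ satisfies \eqref{floc} with $f(r)/L$ in place of $f(r)$ for $r\ge r_0$. Here $f$ and $r_0\ge2$ do not depend on $L$.
\item[(F3)] There are homogeneous unit vectors $\chi_t(s)$ of the matter in each triangle $t$, depending only on the $G$-orbit of the three corner spins, such that $\psi_L\big(\sum_sE_s\otimes\kb{\chi_t(s)}{\chi_t(s)}\big)\to1$ uniformly in $t$.
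\end{description}
\end{defn}

\begin{prop}\label{freeze}
If $a_\omega=0$, there is a frozen sequence, defined for all large $L$, with $\psi_L\sim\omega$.
\end{prop}
\begin{proof}
Write $\omega=\omega_0\alpha$. Put $\Sigma=G$ and $\ell=\sqrt L$. In this proof $\approx$ means equality up to $O(L^{-\infty})$ in norm, uniformly in the position and in the spins.

\emph{Step 1: all straight walls have type $0$.} Let $X$ be a half plane and $\varphi=\omega\beta_g^X\alpha^{-1}$. Replacing $(X,g)$ by $(X^c,g^{-1})$ does not change $\varphi$, so we may assume that $X$ is not a lower half plane. Then there is a sector $X'$ which, outside a bounded set, agrees with $H_U$ in a cone about the positive $x$-axis and with $X$ in a cone about its other boundary ray. By (L1), the wall state of $X'$ is quasi-equivalent on narrower cones to those of $H_U$ and of $X$, respectively. So $\varphi$ has type $a_\omega(g)=0$.

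\emph{Step 2: cutting a wall.} Let $e=(v,v')$ be an edge of the triangulation, and let $X$ be the half plane of points closer to $v$ than to $v'$. Apply Lemma \ref{wall} to $\varphi=\omega\beta_g^X\alpha^{-1}$, with $o$ the midpoint of $e$. By \eqref{walleq}, the GNS vector is $\approx$ the product of the vacuum outside $Z\cup D$ with a homogeneous unit vector $\Psi\in\cH_+\otimes\cH_-\otimes\h_D$. The reduced density matrices of $\Psi$ satisfy $\varrho_{+-}\approx\varrho_+\otimes\varrho_-$.

The rank of $\varrho_{+-}$ is at most $m=\dim\h_D$. Thus the $m$ largest eigenvalues of $\varrho_+\otimes\varrho_-$ have sum $\approx1$, and the same follows for each $\varrho_\pm$. Add neutral ancillas $\cK_\pm=\C^{m|m}$ in a product state. Place $\cK_\pm$ in $D$, on the same side of $e$ as $Z_\pm$. Choose homogeneous unit vectors $\Psi_\pm\in\cH_\pm\otimes\cK_\pm$ with reduced density matrices $\approx\varrho_\pm$. Their parities can be chosen freely. Uhlmann's theorem then gives an even unitary $w_{e,g}$ on $\h_D\otimes\cK_+\otimes\cK_-$ with
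\[
w_{e,g}(\Psi\otimes\mathrm{vacuum})\approx\Psi_+\otimes\Psi_-\otimes\mathrm{vacuum}.
\]
It can be taken even because two vectors of equal parity have an even overlap operator. Consequently $\varphi\Ad w_{e,g}^*$ is $\approx$ a product across the line containing $e$. From now on the ancillas of all edges are included in $\omega$ and $\omega_0$.

\emph{Step 3: moving the symmetry to the spins.} Let $U_v(g)$ be the representation of $G$ on the matter in the hexagonal Voronoi cell of $v$. Put $V_v=\sum_g\kb gg_v\otimes U_v(g)$ and $V=\prod_vV_v$. The automorphism $\Ad V$ intertwines the action of $G$ on the spins alone with the total action. Hence $(\omega_+\otimes\omega)\Ad V$, with the matter now regarded as neutral, is equivalent to $\omega$. For this action $\alpha$ is symmetric. So is the circuit $w$ which applies $w_{e,g}$ with $g=s_{v'}^{-1}s_v$ at each edge. Therefore
\[
\psi_L:=(\omega_+\otimes\omega_0)\gamma_L\sim\omega,\qquad \gamma_L=\alpha\circ\Ad V\circ\alpha^{-1}\circ\Ad w^* .
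\]
Condition (F1) is clear. On the coarse lattice, $V$ and $w$ have bounded range, while $\alpha$ satisfies \eqref{floc} with $CL^2f(cLr)$ for $r\ge1$. This gives (F2).

\emph{Step 4: the matter in a triangle is almost pure.} Given $s$, the state of the matter is $\varphi_s=\omega_0\gamma_s$, where
\[
\gamma_s=\alpha\circ\Ad\prod_vU_v(s_v)\circ\alpha^{-1}\circ\Ad w(s)^* .
\]
We have $\varphi_{gs}=\varphi_s$. On regions of diameter $O(L)$, the automorphisms $\gamma_s^{\pm1}$ enlarge supports by at most $3\ell$, up to $\approx$. A triangle $t$ has distance at least $cL$ from all cells other than those of its corners. So up to $\approx$, $\varphi_s|_t$ depends only on the orbit of the corner spins.

Put $\varphi'=\varphi_s|_t\otimes\varphi_s|_{t^c}$. We claim that $\varphi'\approx\varphi_s$ on every disc of radius $3\ell$. Only discs meeting $\partial t$ need to be considered. Within $100\ell$ of a corner, $\varphi_s\approx\omega_0$ by the invariance of $\omega$. Any other such disc meets a single side $e$, and there $\varphi_s$ is $\approx$ the cut state of Step 2, which is a product across $e$. This proves the claim.

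Let $P=\gamma_s^{-1}(Q)$, where $Q$ is the vacuum projection on the $3\ell$-neighborhood of $t$. Then $1-P$ is bounded by a sum of $O(L^2)$ projections $\gamma_s^{-1}(n_x)$, each with expectation $0$ in $\varphi_s$. By the claim, $\varphi'(P)\approx1$. Hence some homogeneous eigenvector $\chi$ of the density matrix of $\varphi_s|_t$ satisfies $(\langle\chi,\cdot\,\chi\rangle\otimes\varphi_s|_{t^c})(P)\approx1$. But $PAP\approx\varphi_s(A)P$ on the unit ball of the matter algebra of $t$. Thus $\varphi_s|_t\approx\langle\chi,\cdot\,\chi\rangle$. Choosing one such $\chi$ for each orbit of corner spins gives (F3).
\end{proof}

For a frozen sequence, let $k_t(s)$ be the parity of $\chi_t(s)$. This is an invariant element of $\cC^2(\Z_2)$.

\begin{prop}\label{unfreeze}
For large $L$, $k$ has zero variation, so that (D1) assigns to it a class $\xi_L\in H^2(G,\Z_2)$. If $L$ is large and $\xi_L=0$, then $\psi_L\sim\omega_z$ for an invariant $z\in\cL(\Uo)$.
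\end{prop}
\begin{proof}
Now $\approx$ means equality up to $o(1)$, uniformly in the position. Let $\Psi$ be the GNS vector of $\psi_L$. For a vertex $v$ and $i,i'\in\Sigma$, the operator $\kb{i'}{i}_v-\kb{i'}{i'}_v$ annihilates $|+\rangle$. By (F1),
\[
\gamma_L^{-1}(\kb{i'}i_v)\Psi=\kb{i'}{i'}_v\Psi .
\]
The operator on the left changes $s_v$ from $i$ to $i'$ and changes no other spin. By (F2) it is almost supported in the coarse ball $\Lambda$ of radius $r_0$ about $v$. Let $N$ be a set of boundedly many spins which contains those of $\Lambda$ and the corners of its triangles. For configurations $s,s'$ on $N$ which differ only at $v$, we obtain
\begin{equation}\label{flip}
E_{s'}\Psi\approx\big(\kb{s'}s\otimes Y(s,s')\big)\Psi .
\end{equation}
Here $Y(s,s')$ is an even contraction on the matter in $\Lambda$ which depends only on the spins in $\Lambda$. By (F1), $\|E_s\Psi\|^2=|\Sigma|^{-|N|}$ for all $s$. Put $\chi(s)=\bigotimes_{t\subset\Lambda}\chi_t(s)$. Then (F3) and \eqref{flip} give
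\[
|\langle\chi(s'),Y(s,s')\chi(s)\rangle|\approx1 .
\]
As $Y$ is even, $\chi(s)$ and $\chi(s')$ have the same parity. So $k$ has zero variation.

\emph{Removing the parities.} Restrict to those $L$ with $\xi_L=0$. By (D1), $k=dj$ with $j$ invariant and of bounded coarse range. Add an empty neutral Fermion mode, with a Majorana operator $B_t$, to each triangle. For each edge $e$ between triangles $t$ and $t'$, apply the invariant gate $(iB_tB_{t'})^{j_e(s)}$. These gates form three layers. Afterwards the new mode in $t$ has occupation $k_t(s)$, so the matter vector of $t$ is even. An even unitary controlled by the orbit of the corner spins maps it to a fixed product vector. These symmetric circuits preserve (F1) and (F2). We may therefore assume that $\chi_t$ does not depend on $s$.

\emph{Making the phases exact.} Let $z_0(s,s')$ be the phase of $\langle\chi,Y(s,s')\chi\rangle$. Then \eqref{flip} becomes
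\begin{equation}\label{phase}
E_{s'}\Psi\approx z_0(s,s')\,\kb{s'}s\,\Psi .
\end{equation}
The invariance of $\psi_L$ gives $gz_0\approx z_0$. Call a loop of configurations elementary if it is a triangle which changes one spin or a square which changes two. These generate all loops. Iterating \eqref{phase} shows that the product of $z_0$ along an elementary loop is $\approx1$.

Order the vertices. Let $s^{<v}$, respectively $s^{\le v}$, be obtained from $s$ by resetting to the base point all spins at vertices $\ge v$, respectively $>v$. Define the exact variation
\[
z_1(s,s')=\prod_v\frac{z_0(s'^{<v},s'^{\le v})}{z_0(s^{<v},s^{\le v})}.
\]
Only boundedly many factors differ from $1$. By the elementary loops, the factor at $v$ is $\approx z_0(s^{\le v},s'^{\le v})/z_0(s^{<v},s'^{<v})$. The product telescopes, so $z_1\approx z_0$. Next put
\[
z=z_1\exp\Big(\frac1{|G|}\sum_g\log\frac{gz_1}{z_1}\Big).
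\]
The logarithms are uniformly small, so they sum to exactly zero along elementary loops. Thus $z$ is a variation of bounded coarse range. It is invariant, and $z\approx z_0$.

By \eqref{phase}, $\psi_LD_z(\kb{s'}s)\approx|\Sigma|^{-|N|}$. Summing over configurations gives $\psi_LD_z(\kb++_v)\approx1$. Hence on each coarse site the invariant state $\psi_LD_z$ is $\approx$ the trivial state $\tau=\omega_+\otimes\bigotimes_t\chi_t$. Moreover $\gamma_LD_z$ is $f$-local on the coarse lattice, with $f$ independent of $L$. For large $L$, Lemma \ref{newton} gives $\psi_LD_z\alpha=\tau$ with $\alpha$ symmetric. Since $L$ is now fixed, $\alpha$ is also quasi-local on the original lattice. The circuit $D_z$ commutes with $G$, so $D_z\alpha D_z^{-1}$ is symmetric. Therefore $\psi_L\sim\tau D_z^{-1}\sim\omega_z$.
\end{proof}

The class $\xi_L$ is defined at a finite scale, while $\kappa$ is defined at infinity. They can be compared without any computation.

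\begin{lem}\label{compare}
For a frozen sequence and large $L$, we have $a_{\psi_L}=0$ and $\kappa(\psi_L)=\xi_L$.
\end{lem}
\begin{proof}
It suffices to treat subsequences on which $\xi_L=\xi$ is constant. Let $p:G'\to G$ be the central extension by $\Z_2$ with class $\xi$. By the five-term exact sequence, the kernel of $p^*$ on $H^2(G,\Z_2)$ is $\{0,\xi\}$. Pull $\psi_L$ back to $G'$, and enlarge $\Sigma$ to $\Sigma\times G'$ by stacking with $|+\rangle$. This is a frozen sequence for $G'$ with class $p^*\xi=0$. Proposition \ref{unfreeze} and Lemma \ref{diag} show that $a$ and $\kappa$ vanish on $p^*\psi_L$. Thus, for every frozen sequence and large $L$,
\begin{equation}\label{dich}
a_{\psi_L}=0,\qquad\kappa(\psi_L)\in\{0,\xi_L\}.
\end{equation}
Let $\psi'_L\sim\omega_*\otimes\omega_*$ be given by Proposition \ref{freeze}, with classes $\xi_L'$. Then $\psi_L\otimes\psi_L'$ is a frozen sequence for $G\times\Z_2$ with class $\xi_L+\xi'_L$. Its invariant $\kappa(\psi_L)+\kappa(\psi_L')$ is nonzero on the factor $\Z_2$, by Lemma \ref{free}. By \eqref{dich} it equals $\xi_L+\xi_L'$. Restrict this equality to $G$.
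\end{proof}

\subsection{Proof of Theorem \ref{states}}

\begin{prop}\label{iso}
$I:\cS_0(G)\to\cG_0(G)$ is an isomorphism.
\end{prop}
\begin{proof}
Suppose that $I(\omega)=0$. Take the frozen sequence of Proposition \ref{freeze}. For large $L$, Lemma \ref{compare} gives $\xi_L=0$. Then $\omega\sim\omega_z$ by Proposition \ref{unfreeze}, and $\omega$ represents $0$ by Lemma \ref{diag}. A homomorphism from a commutative monoid onto a group is an isomorphism if only $0$ is mapped to $0$. So it remains to prove surjectivity.

The image contains $H^3(G,\Uo)$, by (D2) and Lemma \ref{diag}. It is therefore enough to realize each class $[\kappa]$ for which $(-1)^{\kappa\cup\kappa}=\delta c$ has a solution. We use the models of \cite{GW2} in circuit form, following the ideas of \cite{CKR,EF}. Take $\kappa$ and $c$ homogeneous and normalized, and let $\Sigma=G$. Order the vertices, and put a neutral mode with a Majorana operator $B_t$ in each triangle.

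For finitely supported $\Z_2$-valued $1$-cochains on the triangulation, set
\[
b(\lambda,\lambda')=\int(\lambda\cup\lambda'+\lambda\cup_1d\lambda').
\]
The coboundary formula for $\cup_1$ gives
\[
b(\lambda,\lambda')+b(\lambda',\lambda)=\int(d\lambda\cup_1\lambda'+\lambda'\cup_1d\lambda)=\sum_td\lambda(t)\,d\lambda'(t).
\]
This is the commutation sign of the even monomials $\prod_tB_t^{d\lambda(t)}$. For an edge $e$ between $t$ and $t'$, let $T_e$ be a multiple of $B_tB_{t'}$ with $T_e^2=(-1)^{b(e,e)}$. The ordered products
\[
T(\lambda)=(-1)^{\sum_{e<e'}b(e,e')\lambda_e\lambda_{e'}}\prod_eT_e^{\lambda_e}
\]
satisfy $T(\lambda)T(\lambda')=(-1)^{b(\lambda,\lambda')}T(\lambda+\lambda')$. On the coboundaries of finitely supported $\mu$, the map $T$ is a $\pm1$-valued character. Extend this character to all $\lambda$ and absorb it in the signs of the $T_e$. Then
\begin{equation}\label{gauge}
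T(\lambda+d\mu)=(-1)^{\int d\lambda\cup\mu}\,T(\lambda).
\end{equation}

Let $s$ be constant outside a finite set, and let $x\in G$. Writing $s_0,s_1,s_2$ for the spins at the ordered vertices of a cell, put
\[
\lambda_x=\kappa(s_0,s_1,x),\qquad W_x(s)=T(\lambda_x)\prod_tc(s_0,s_1,s_2,x)^{\pm1},
\]
where the exponent is the orientation of $t$. We have $d\lambda_x=\kappa(s_0,s_1,s_2)$, and $\lambda_x+\lambda_y=d\mu$ with $\mu=\kappa(s_0,x,y)$. The constant value of $\mu$ at infinity does not affect \eqref{gauge}. Multiply the identities
\[
\delta c(s_0,s_1,s_2,x,y)^{\pm1}=(-1)^{\kappa(s_0,s_1,s_2)\kappa(s_2,x,y)}
\]
over all triangles. The edge terms cancel, and \eqref{gauge} gives $W_x(s)=W_y(s)$. Hence $W_1(gs)=W_{g^{-1}}(s)=W_1(s)$.

The formula for $W_1$ defines a finite depth circuit of even gates controlled by the spins, and the gates are trivial where $s$ is locally constant. Its action on a local operator can be computed with configurations which are constant outside a finite set. It therefore commutes with $G$. Applied to $\omega_+$ and the empty modes, it gives an SPT state for each $L$. These states form a frozen sequence with $k=\kappa(s_0,s_1,s_2)$. In (D1) we can take $\lambda=\lambda_1$ and $\mu_g=\kappa(s_0,1,g)$, and then $\xi(g,h)=\kappa(1,g,gh)$. By Lemma \ref{compare}, the class $[\kappa]$ is realized.
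\end{proof}

Since $2\omega\in\cS_0(G)$ for every $\omega$, it follows that $\cS(G)$ is a group. In $\cG(\Z_2)\cong\Z_8$, the elements with $a=0$ and $[\kappa]\ne0$ are $\pm2$. By Lemma \ref{free}, we can fix a generator $x$ of $\cG(\Z_2)$ with $I(2\omega_*)=2x$. For $\omega\in\cS(G)$, regard $a=a_\omega$ as a homomorphism $G\to\Z_2$, and define
\begin{equation}\label{Ind}
\Ind(\omega)=I(\omega-a^*\omega_*)+a^*x .
\end{equation}
This map is natural, preserves $a$ and extends $I$. By Proposition \ref{iso} it is bijective. It is additive if and only if
\[
y(a,b)=I\big(a^*\omega_*+b^*\omega_*-(a+b)^*\omega_*\big)-\big(a^*x+b^*x-(a+b)^*x\big)\in\cG_0(G)
\]
vanishes for all $a,b\in H^1(G,\Z_2)$.

By naturality we may take $G=\Z_2^2$, with $a,b$ the coordinates. The element $y(a,b)$ restricts to zero on the two coordinate subgroups. On the diagonal it restricts to $I(2\omega_*)-2x=0$. Restriction to these three subgroups is injective on $H^2(\Z_2^2,\Z_2)$, which has the basis $a^2,b^2,ab$. It is also injective on $H^3(\Z_2^2,\Uo)\cong\Z_2^3$, which has the basis $(-1)^{a^3},(-1)^{b^3},(-1)^{a^2b}$. The exact sequence following \eqref{law} gives $y(a,b)=0$.

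For spin systems, run the same arguments with purely even spaces, assuming $\dim\h_x\ge2$ in Lemma \ref{powers}. Then $a$, $\kappa$ and $k$ vanish identically, and $I$ takes values in $H^3(G,\Uo)$. No Fermion modes are added in Proposition \ref{unfreeze}, and Lemma \ref{compare} is not needed. Propositions \ref{freeze} and \ref{unfreeze} show that every SPT state is equivalent to some $\omega_z$. Lemma \ref{diag} and (D2) show that $I$ is an isomorphism. This proves Theorem \ref{states}.\qed

\subsection{Finite range interactions}

To return to $\sim_\beta$, we have to replace quasi-local automorphisms by paths of finite range interactions. We adapt the continuity argument of \cite{BH}. In this subsection the on-site action need not come from a linear representation. Interactions which define the same derivation are identified.

We use the following facts from \cite{BMNS,NSY}. The image of an interaction $V$ under a quasi-local automorphism, its commutator with an interaction $H$, and the quasi-adiabatic generator
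\[
\mathcal D_H(V)=\int W(u)\,\tau^H_u(V)\,du
\]
are again interactions. Each of their norms is bounded by a constant times some $\|V\|_{p}$. Here $\tau^H$ is the dynamics of $H$, and $W$ is a rapidly decreasing function which depends only on a chosen lower bound for the gap. If $H+V_t$ is a $C^1$ bounded perturbation whose lowest eigenvalue stays simple with such a gap, then its ground state is transported by the flow generated by $\mathcal D_{H+V_t}(\dot V_t)$.

If a state is stationary for $H$, we also write $H$ for the GNS Hamiltonian, normalized to annihilate the GNS vector $\Omega$. The local vectors are a core for it. Put $N_X=\sum_{x\in X}n_x$ and $N=N_{\Z^2}$.

\begin{lem}\label{form}
Let the product state $\omega_0$ be stationary for $V$. Then $\pm V\le C\|V\|_{p_0}N$ on local vectors, with universal $C$ and $p_0$. If $V\ge\lambda N$ for some $\lambda>0$, then $\omega_0$ is the only ground state of $V$.
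\end{lem}
\begin{proof}
Let $\Omega_Z$ be the vacuum of $Z$. Decompose $(V(Z)-\omega_0(V(Z)))\Omega_Z$ orthogonally as $\sum_Rv_{Z,R}\otimes\Omega_{Z\setminus R}$, according to the smallest rectangle $R$ containing all excited sites. Stationarity, tested on the operators $\kb v{\Omega_R}$, gives $\sum_Zv_{Z,R}=0$ for each $R$. So we may subtract from $V(Z)$ the operator
\[
\omega_0(V(Z))+\sum_{R\subset Z}\big(\kb{v_{Z,R}}{\Omega_R}+\kb{\Omega_R}{v_{Z,R}}\big)
\]
without changing the derivation. The norms increase by a factor polynomial in $\diam Z$. Now $V(Z)\Omega_Z=0$, and hence $\pm V(Z)\le\|V(Z)\|N_Z$. Summation gives the first assertion.

Let $\varphi$ be a ground state, averaged with the grading if necessary. For a square $\Lambda$, put $b_\Lambda=\sum\|V(Z)\|\varphi(N_Z)$, summed over the $Z$ which meet both $\Lambda$ and $\Lambda^c$. Sum the ground state inequalities for $A_i=\kb{\Omega_\Lambda}i$ over a homogeneous orthonormal basis of $\h_\Lambda$. Since $\sum_iA_i^*N_ZA_i\le N_Z$, this gives $\sum_{Z\subset\Lambda}\varphi(V(Z))\le2b_\Lambda$. Evaluating $V\ge\lambda N$ in the state $\varphi|_\Lambda\otimes\omega_0|_{\Lambda^c}$ then gives $\lambda\varphi(N_\Lambda)\le3b_\Lambda$. Put $F(r)=\varphi(N_{[-r,r]^2})$, and average over $R\le r<2R$. We get
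\[
F(R)\le CR^{-1}F(3R)+O(R^{-\infty}).
\]
Starting from $F(R)=O(R^2)$, three iterations give $F(R)=O(R^{-1})$. As $F$ is increasing, $F=0$. Thus every ground state equals $\omega_0$.
\end{proof}

We call $H$ \emph{$(\lambda,\gamma)$-coercive} at $\omega=\omega_0\alpha$ if $\omega$ is stationary, $H\ge\lambda\,\alpha^{-1}(N)$ and $H\ge\gamma(1-\kb\Omega\Omega)$. For $\lambda,\gamma>0$, Lemma \ref{form} shows that $\omega$ is then the unique gapped ground state of $H$.

\begin{lem}\label{stab}
Fix $\gamma>0$ and bounds, in each norm, for $H$, $\dot V_t$ and the generator of $\alpha$. There are $p$ and $\varepsilon>0$, independent of $\lambda$, with the following property. Let $H$ be $(\lambda,\gamma)$-coercive at $\omega=\omega_0\alpha$. Let $V_t$, $t\in[0,1]$, be a $C^1$ path of interactions with $V_0=0$ and $\|\dot V_t\|_p\le\varepsilon\lambda$. Then $H+V_t$ is $(\lambda/2,\gamma/2)$-coercive at $\omega\alpha_t$, where $\alpha_t$ is generated by $\mathcal D_{H+V_t}(\dot V_t)$ for the gap $\gamma/2$.
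\end{lem}
\begin{proof}
Conjugating by $\alpha$, we may assume $\omega=\omega_0$. Write $\alpha_t(H+V_t)=H+V_t'$. Differentiation in $t$ gives $\|V_t'\|_{p_0}\le C\varepsilon\lambda$ if $p$ is large. If $\omega_0$ is stationary for $V_t'$, Lemma \ref{form} gives
\begin{equation}\label{boot}
H+V_t'\ge\tfrac34H
\end{equation}
for small $\varepsilon$, and the assertion follows.

To prove stationarity, first keep only the terms of $V_t$ in a finite square. As long as the lowest eigenvalue of $H+V_t$ is simple with gap at least $\gamma/2$, its ground state is $\omega_0\alpha_t$. Then stationarity holds, and \eqref{boot} improves the gap to $3\gamma/4$. By continuity of the spectrum this persists up to $t=1$. As the square increases to $\Z^2$, the generators and $V_t'$ converge termwise with uniform bounds. Stationarity passes to the limit.
\end{proof}

\begin{prop}\label{finite}
Every SPT state is related by a symmetric automorphism to the unique gapped ground state of an invariant finite range interaction. If two such interactions $\Phi_0,\Phi_1$ have SPT ground states related by a symmetric automorphism, then $\Phi_0\sim_\beta\Phi_1$.
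\end{prop}
\begin{proof}
For an SPT state $\omega_0\alpha$, the $G$-average of $\alpha^{-1}(N)$ is $(|G|^{-1},1)$-coercive. Truncate it at a large range and apply Lemma \ref{stab} to the linear path. The flow is symmetric, and the first assertion follows.

For the second, let $\omega_0\alpha_s$ be the path of invariant states given by the symmetric automorphism. Parametrize it so that it is constant on $[0,\frac13]$ and on $[\frac23,1]$. Let $N_s$ be the $G$-average of $\alpha_s^{-1}(N)$. It is Lipschitz in $s$ in each norm. Take a smooth partition of unity $\mu_0+\lambda+\mu_1=1$ on $[0,1]$, with $\mu_0,\mu_1$ supported in these two intervals, $\mu_0(0)=\mu_1(1)=1$, and $\lambda>0$ on $(0,1)$. Then $\mu_0\Phi_0+\lambda N_s+\mu_1\Phi_1$ is $(\lambda(s)/|G|,\gamma)$-coercive, with $\gamma>0$ independent of $s$.

By truncation and mollification, choose a smooth invariant path $\tilde N_s$ of fixed finite range with $\sup_s\|\tilde N_s-N_s\|_p\le\varepsilon/|G|$. By Lemma \ref{stab},
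\[
\Phi(s)=\mu_0(s)\Phi_0+\lambda(s)\tilde N_s+\mu_1(s)\Phi_1
\]
has a unique ground state $\varphi_s$ with gap at least $\gamma/2$. This gives conditions 1--6 of \cite[Definition 1.3]{2df}.

Condition 7 asks that $\varphi_s(A)$ be differentiable for $A$ with stretched exponential tails, with derivative bounded by the corresponding weighted norm of $A$. For $0<s<1$, apply Lemma \ref{stab} to $H=\Phi(s)$ and a short piece of the path. This gives
\[
\frac d{ds}\varphi_s(A)=\varphi_s\big(i[\mathcal D_{\Phi(s)}(\dot\Phi(s)),A]\big).
\]
The generator here is termwise continuous and uniformly bounded on all of $[0,1]$. The states $\varphi_s$ are weak$^*$ continuous at the endpoints, by uniqueness of the ground state. So the formula extends to $[0,1]$, and it gives the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

On a single site of a system $(d,U)$, the group may act projectively or by odd unitaries. On two sites it acts by even unitaries, and on $2|G|$ sites the projective class vanishes. We therefore group the sites into squares of side $2|G|$, compatibly with the half planes used in \cite{2df}. This gives a system in our sense.

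By automorphic equivalence \cite[Section 3]{2df}, the ground state $\omega_\Phi$ of $\Phi\in\PSL$ is an SPT state, and $\sim_\beta$ implies that the ground states are related by a symmetric automorphism. We set $\Ind(\Phi)=\Ind(\omega_\Phi)$. Theorem \ref{states} gives (ii) and the ``if'' part of (iv).

All graded representations of bounded dimension embed in one Fock space $\mathfrak F$, taken over sufficiently many copies of $\ell^2(G)$. This is the on-site space of a system $(d',U')$. States and quasi-local automorphisms extend along such embeddings. The class of a state is unchanged: after stacking we may assume that its system has a trivial state, and then we exchange the two copies of $\h_x$ in $\h_x\otimes\mathfrak F$. Using one site in each square and the Fock vacuum at the others, we can thus realize any of our systems inside a system $(d',U')$.

If $\Ind(\Phi_0)=\Ind(\Phi_1)$, we obtain \eqref{stable} for the two ground states, with $\tau,\tau'$ on a common system $(d',U')$. Let $\Phi_0',\Phi_1'$ be the on-site interactions $\sum_xn_x$ of $\tau$ and $\tau'$. Proposition \ref{finite} completes the proof of (iv).

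Similarly, Theorem \ref{states} and Proposition \ref{finite} realize every value of the index by the unique gapped ground state of an invariant finite range interaction $\Phi$. Any two product states of a system $(d',U')$ are related by a circuit: correct the parities by Majorana bilinears along each row, and then apply even on-site unitaries. So Proposition \ref{finite}, applied to the trivial group, connects $\Phi$ to $\Phi_p$. Thus $\Phi\in\PSL$, and (iii) follows.

For (i) we need an algebraic observation.

\begin{lem}\label{shapiro}
Let $a\ne0$ and $K=\ker a$. An element $[c,\kappa,a]\in\PDz$ is determined by $a$ and by the class $[c^{+}|_K,\kappa^{+}|_K,0]\in\cG_0(K)$ of its first components.
\end{lem}
\begin{proof}
The doubled coefficient modules are coinduced from $K$. By Shapiro's lemma, restriction of the first component is an isomorphism on cohomology. Suppose that $(c,\kappa,a)$ and $(c',\kappa',a)$ have equivalent restrictions. Extend the cochains $m,\sigma$ of this equivalence to $G$ and apply them. We may then assume that the restrictions are equal. By injectivity in degree two, $\kappa'=\kappa+\delta m$ for some $m$, and $m^+|_K$ is a cocycle. By surjectivity in degree one, we can subtract a cocycle from $m$ so that $m^+|_K=0$. After applying this $m$ we have $\kappa=\kappa'$, and $c'/c$ is a cocycle with trivial restriction. By injectivity in degree three, it is a coboundary.
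\end{proof}

We recall the definition of $\cT_\Phi$ from \cite[Section 5]{2df}; see also \cite[Section 2]{CRT}. Its last component is $a=a_{\omega_\Phi}$. On $K=\ker a$, its first components are obtained as follows. There are automorphisms $\eta_{gL},\eta_{gR}$, supported in the left and right halves of a horizontal double cone, and unitaries $W_g$ and $u_R(g,h)$, of parities $b_g$ and $\kappa(g,h)$. In the GNS representation of $\omega_\Phi$ they satisfy
\[
\Ad W_g=\beta_g^U(\eta_{gL}\otimes\eta_{gR})^{-1},\qquad
\Ad u_R(g,h)=\theta_g\theta_h\theta_{gh}^{-1},\qquad\theta_g:=\beta_g^U\eta_{gR}^{-1}.
\]
In the notation of \cite{2df} this representation is $(\pi_L\alpha_L\hat\otimes\pi_R\alpha_R)\Upsilon$, with $\Upsilon$ supported outside the double cone. The phase $c_R$ is defined by
\[
W_gu_R(h,k)W_g^*\,u_R(g,hk)=c_R(g,h,k)\,u_R(g,h)\,u_R(gh,k).
\]
By \cite[Lemma 2.4]{2df}, the components in $\PDz$ are $\kappa$ and $\tilde c(g,h,k)=(-1)^{b_g\kappa(h,k)}c_R(g,h,k)$.

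The $\theta_g$ are lifts in our sense, and they act on $M$ as $\Ad W_g$. Our implementers are $u=u_R\Gamma^{\kappa}$, where $\Gamma$ is the grading operator. Substitution in \eqref{cdef} gives
\[
c(g,h,k)=(-1)^{\kappa(h,k)\kappa(g,hk)+\kappa(g,h)\kappa(gh,k)}\,\tilde c(g,h,k).
\]
The sign is $\delta(i^{\kappa})(g,h,k)$, with $\kappa$ taking the values $0,1\in\Z$. Hence the restriction of $\cT_\Phi$ is the invariant $I$ of $\omega_\Phi$ with symmetry $K$. By naturality, this is the restriction of $\Ind(\Phi)$ to $K$.

If $a\ne0$, Lemma \ref{shapiro} now gives $\cT_\Phi=\Delta(\Ind(\Phi))$. If $a=0$, then $K=G$ and the two components of $\cT_\Phi$ are defined by identical conditions. We can make the same choices for both, and the same equality holds. This proves (i).\qed

\end{document}
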